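# Parameterized Approximation and Inapproximability for Independent Set of Boxes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A maximum independent set of axis-parallel rectangles can be approximated within a constant factor in polynomial time [Mitchell, FOCS'21]. For axis-parallel boxes of fixed dimension $d\ge 3$, the best known ratio is $O(\log^{d-2}n)$, and the known hardness excludes only an approximation scheme [Chlebík and Chlebíková, SODA'05]. We settle whether a constant factor is possible for boxes.

- It is possible in FPT time. Building on the grid method for rectangles [Grandoni, Kratsch, and Wiese, ESA'19], we give a $4^{d-1}$-approximation in time $k^{O(k)}n^{O(1)}$, where $k$ is the solution size. This yields an $O(\delta^{-d})$-approximation in time $2^{O(\mathrm{OPT}^{\delta})}n^{O(1)}$ for every $\delta\in(0,1]$.
- It is impossible in polynomial time unless $\mathsf P=\mathsf{NP}$, already for $d=3$. For some $\gamma>0$, even the ratio $(\log n)^{\gamma}$ is impossible unless $\mathsf{NP}$ has quasi-polynomial-time algorithms. Both lower bounds also hold for coloring boxes.

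Under the Exponential Time Hypothesis, the best ratio attainable in time $2^{O(n^\delta)}$ is therefore $(1/\delta)^{\Theta(1)}$ as $\delta\to0$.

## 1 Introduction

Geometry often makes the independent set problem much easier to approximate than it is in general graphs. Cubes and other fat objects admit a polynomial-time approximation scheme (PTAS) in every fixed dimension [7, 13]. In the plane, good approximations exist without fatness: axis-parallel rectangles admit a constant factor [23] and a quasi-polynomial-time approximation scheme (QPTAS) [1].

Grandoni, Kratsch, and Wiese [17] showed that rectangles also admit a *parameterized approximation scheme* (PAS). Given $k$ and $\varepsilon>0$, such a scheme runs in time $f(k,\varepsilon)n^{g(\varepsilon)}$, and it finds $k/(1+\varepsilon)$ disjoint objects whenever $k$ exist. For fixed $\varepsilon$ this running time is *fixed-parameter tractable* (FPT), i.e., of the form $f(k)n^{O(1)}$. We study which of these guarantees survive for boxes in dimension three and higher.

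### 1.1 Our results and techniques

A *box* is a product $B=B^{(1)}\times\dots\times B^{(d)}$ of nonempty bounded open intervals. Only the order of the endpoints matters, so we may take them to be integers. The input of *maximum independent set of boxes* (MISB) is a set of $n$ boxes. The task is to select as many pairwise disjoint boxes as possible, and $\mathrm{OPT}$ denotes this maximum. In *box coloring* the task is to partition the input into as few independent sets as possible. The dimension $d$ is a constant throughout.

Divide and conquer removes one dimension at the price of a factor $O(\log n)$, so the constant factor for rectangles gives an $O(\log^{d-2}n)$-approximation for MISB. The problem is APX-hard for $d\ge3$ [10]. To our knowledge, it was open in every fixed dimension $d\ge 3$ whether a constant factor is possible.

**Algorithms.** Our first result is a constant factor in FPT time, together with an approximate kernel.

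**Theorem 1.** *There is an algorithm for MISB that, given $k\in\mathbb N$, runs in time $k^{O(k)}n^{O(1)}$ and either finds an independent set of size at least $k/4^{d-1}$ or correctly reports that $\mathrm{OPT}<k$. Moreover, in polynomial time one can select at most $k^{2d}$ input boxes that, if $\mathrm{OPT}\ge k$, include an independent set of size at least $k/4^d$.*

We follow the strategy of [17]. We build a small grid such that every object contains a grid point, thin out the optimum until the grid resolves most of its interactions, and guess the grid positions of what remains. In [17] the thinning uses planar separators. For $d\geq 3$ the interactions are not planar, so we use a random cut in each of $d-1$ directions and handle the last direction greedily.

Coarsening the grid splits the instance into independent groups with small optima. This gives a trade-off between time and ratio.

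**Theorem 2.** *For every $\delta\in(0,1]$, MISB has an $O(\delta^{-d})$-approximation algorithm with running time $2^{O(\mathrm{OPT}^{\delta})}n^{O(1)}$.*

**Lower bounds.** Theorem 2 might suggest that a constant factor is also possible in polynomial time. Our main result is that it is not. We write ETH for the Exponential Time Hypothesis.

**Theorem 3.** *There are constants $\gamma,\kappa>0$ such that the following holds for MISB and for box coloring in every dimension $d\ge3$.*

1. *There is no polynomial-time constant-factor approximation unless $\mathsf P=\mathsf{NP}$.*
2. *There is no polynomial-time $(\log n)^\gamma$-approximation unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{O(\log^3 n)})$.*
3. *For every constant $\rho\ge2$ and $\delta=\rho^{-\kappa}$, there is no $\rho$-approximation with running time $2^{O(n^\delta)}$ unless ETH fails.*

Under the assumption in part 2, the approximability of MISB is thus $(\log n)^{\Theta(1)}$ for each fixed $d\ge3$. We do not determine the exponent.

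We reduce from Label Cover. Labels are represented by pairwise incomparable points $(i,M+1-i)$, in the way that [17] represents numbers by tiles of incomparable sizes. Two antichains of such points let a rectangle cover any prescribed pair of labels and no other label. We then place further copies of the construction inside the labels. A copy becomes unavailable when a selected box covers its label. A satisfying labeling covers few labels and leaves room for many rounds of recursion. If no good labeling exists, every large selection covers many labels, and the room runs out much sooner.

Finally, the constant in Theorem 1 cannot be replaced by $1+\varepsilon$.

**Theorem 4.** *Assuming ETH, MISB has no PAS for $d\ge3$.*

### 1.2 Related work

For rectangles, the ratio $O(\log n)$ [2] was improved to $O(\log\log n)$ by Chalermsook and Chuzhoy [8] and to a constant by Mitchell [23]; see also [16]. Chalermsook and Walczak [9] obtained $O(\log\log n)$ with weights, and a logarithmic ratio for coloring. The QPTAS extends to all graph classes excluding an induced minor [3].

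The grid of [17] was used for weighted rectangles by Cslovjecsek, Pilipczuk, and Węgrzycki [11], from whom we borrow the notion of a type. The grouping result of [17] has recently been applied in polynomial-time algorithms as well [15]. For unit cubes in $\mathbb R^d$, lower bounds on the running time of approximation schemes are given in [5].

It is well known that boxes differ combinatorially from rectangles. Burling [4] constructed triangle-free families in $\mathbb R^3$ with unbounded chromatic number. Tomon [26] constructed families in which the ratio of piercing number to independence number is unbounded. These results give no computational lower bounds. Like them, we use boxes that become thinner in some directions as they become longer in others.

Recursive composition of Label Cover was used by Halperin and Krauthgamer [19] for Group Steiner Tree. Counting the labels needed to cover many constraints is the Min-Rep viewpoint of Kortsarz [20]. Our Label Cover instances come from 3-coloring, following Feige et al. [14].

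## 2 A Parameterized Approximation Algorithm for MISB

Section 2.1 constructs the grid, and Section 2.2 finds a large part of the optimum that the grid describes well. Section 2.3 proves Theorem 1.

### 2.1 Definition of the grid

The next lemma is the greedy construction of [17], applied in each direction.

**Lemma 5.** *For each $j\in[d]$ one can compute in polynomial time a set $\mathcal L_j$ of non-integers that meets $B^{(j)}$ for every input box $B$, together with an independent set of $|\mathcal L_j|$ boxes.*

*Proof.* As long as some interval $B^{(j)}$ misses $\mathcal L_j$, pick such a box with the smallest upper endpoint $y$ in direction $j$, and add $y-1/2$ to $\mathcal L_j$. Every interval picked later has upper endpoint at least $y$ and misses $y-1/2$, so its lower endpoint is at least $y$. Hence the picked boxes are pairwise disjoint. ∎

The set $\mathcal L_j$ cuts the real line into $|\mathcal L_j|+1$ open intervals. We call them *$j$-slabs* and number them from left to right. Let $\mathrm{lo}_j(B)$ and $\mathrm{hi}_j(B)$ be the numbers of the slabs containing the lower and the upper endpoint of $B^{(j)}$. By Lemma 5,
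$$\mathrm{lo}_j(B)<\mathrm{hi}_j(B).$$
The *type* of $B$ is the list of these $2d$ numbers.

### 2.2 Separated sets of boxes

Let $J\subseteq[d]$. A set $S$ of boxes is *$J$-separated* if $\mathrm{hi}_j(B)\ne\mathrm{lo}_j(B')$ for all $B,B'\in S$ and $j\in J$.

**Lemma 6.** *Every set $S$ of input boxes has a $J$-separated subset of size at least $|S|/4^{|J|}$.*

*Proof.* We use the standard random directed cut. For each $j\in J$, declare each $j$-slab *opening* or *closing*, independently and with equal probability. Keep $B$ if, for every $j\in J$, slab $\mathrm{lo}_j(B)$ is opening and slab $\mathrm{hi}_j(B)$ is closing. These are conditions on $2|J|$ different slabs, so $B$ is kept with probability $4^{-|J|}$. The kept boxes are always $J$-separated. ∎

**Lemma 7.** *Let $B_1,B_2$ belong to a $J$-separated set, and let $C_1,C_2$ be boxes of the same types as $B_1,B_2$, respectively. For $j\in J$, the intervals $C_1^{(j)},C_2^{(j)}$ intersect if and only if $B_1^{(j)},B_2^{(j)}$ do.*

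*Proof.* If $\mathrm{hi}_j(B_1)<\mathrm{lo}_j(B_2)$ or $\mathrm{hi}_j(B_2)<\mathrm{lo}_j(B_1)$, then both pairs of intervals are disjoint. Otherwise, since equality is excluded, $\mathrm{hi}_j(B_1)>\mathrm{lo}_j(B_2)$ and $\mathrm{hi}_j(B_2)>\mathrm{lo}_j(B_1)$. Then both pairs intersect. ∎

### 2.3 The algorithm

*Proof of Theorem 1.* If $|\mathcal L_j|\ge k$ for some $j$, then Lemma 5 supplies $k$ disjoint boxes, which proves both claims. Otherwise there are at most $k^{2d}$ types.

Call $B^{(2)}\times\dots\times B^{(d)}$ the *shadow* of $B$, and write $B^{(1)}=(\mathrm{left}(B),\mathrm{right}(B))$. Let $k'=\lceil k/4^{d-1}\rceil$. We try all $k^{O(k)}$ sequences $\tau_1,\dots,\tau_{k'}$ of types.

For each sequence we choose boxes $C_1,\dots,C_{k'}$ in turn. An input box $C$ is *eligible* in step $i$ if it has type $\tau_i$ and $\mathrm{left}(C)\ge\mathrm{right}(C_h)$ for every $h<i$ such that the shadows of $C$ and $C_h$ intersect. We let $C_i$ be an eligible box minimizing $\mathrm{right}(C_i)$, and abandon the sequence if there is none. A completed run yields $k'$ disjoint boxes. If no run is completed, we report $\mathrm{OPT}<k$.

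Suppose that $\mathrm{OPT}\ge k$. Lemma 6 gives a $\{2,\dots,d\}$-separated independent set $B_1,\dots,B_{k'}$, which we sort by left endpoint. Consider the run in which $\tau_i$ is the type of $B_i$. We show by induction that $B_i$ is eligible in step $i$, and hence that $\mathrm{right}(C_i)\le\mathrm{right}(B_i)$.

Let $h<i$ be such that the shadows of $C_h$ and $B_i$ intersect. By Lemma 7 the shadows of $B_h$ and $B_i$ intersect too. Since $B_h$ and $B_i$ are disjoint and sorted,
$$\mathrm{left}(B_i)\ge\mathrm{right}(B_h)\ge\mathrm{right}(C_h).$$
So $B_i$ is eligible, and this run is completed.

For the second claim, keep one input box of each type that occurs. If $\mathrm{OPT}\ge k$, Lemma 6 gives a $[d]$-separated independent set of size at least $k/4^d$. By Lemma 7, replacing each of its boxes by the kept box of the same type preserves pairwise disjointness. ∎

## 3 A Subexponential Approximation Algorithm for MISB

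We now combine Theorem 1 with the usual multi-way divide and conquer (see, e.g., [6]), carried out on the grid.

*Proof of Theorem 2.* Let $r=\lceil2d/\delta\rceil$, and let $b\geq 2$ be the least integer with $b^r>\max_j|\mathcal L_j|$. Lemma 5 gives $b\le2\,\mathrm{OPT}^{1/r}$.

The *rank* of the $i$-th smallest element of $\mathcal L_j$ is the largest $h$ such that $b^h$ divides $i$. It lies in $\{0,\dots,r-1\}$. The *class* of a box $B$ is the vector $(h_1,\dots,h_d)$, where $h_j$ is the largest rank in $\mathcal L_j\cap B^{(j)}$. One of the $r^d$ classes contains an independent set of size at least $\mathrm{OPT}/r^d$.

Fix a class $(h_1,\dots,h_d)$. In each direction $j$, cut space at all elements of $\mathcal L_j$ whose rank exceeds $h_j$. Every box of the class lies inside one of the resulting cells. The boxes in one cell form a *group*, and boxes from different groups are disjoint.

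In direction $j$, a cell spans fewer than $b$ elements of rank $h_j$. Each box of its group spans one of them. The group is therefore pierced by fewer than $b^d$ points, so its optimum is less than $b^d$.

Running Theorem 1 for $k=1,\dots,b^d$ gives a $4^{d-1}$-approximation for each nonempty group. We take the union of these solutions within each class and return the largest union. The ratio is $4^{d-1}r^d=O(\delta^{-d})$. There are at most $n$ nonempty groups, so the running time is $2^{O(b^d\log b)}n^{O(1)}$. Finally, $b^d\log b\le b^{2d}=O(\mathrm{OPT}^\delta)$. ∎

## 4 Hardness of Independent Set of Boxes

It suffices to prove Theorem 3 for $d=3$, since multiplying all boxes by $(0,1)^{d-3}$ preserves their intersections.

A *Label Cover* instance has two disjoint sets $U,V$ of variables, a label set $[q]$, and a set $E\subseteq U\times V$ of *constraints*. Each constraint $e=(u,v)$ has a set of *options* $(a,b)\in[q]^2$. A labeling $\sigma:U\cup V\to[q]$ *satisfies* $e$ if $(\sigma(u),\sigma(v))$ is an option of $e$, and we then say that $\sigma$ *selects* this option. A *literal* is a pair $(w,a)$ of a variable and a label. The option $(a,b)$ of $(u,v)$ *uses* the literals $(u,a)$ and $(v,b)$.

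The following lemma is derived in Appendix A from the PCP theorem and parallel repetition.

**Lemma 8.** *There is a constant $c>0$ with the following property. Given a 3SAT formula of size $m$ and an integer $t\ge1$, one can construct in time $m^{O(t)}$ a Label Cover instance with $|U|=|V|$, with $q=18^t$ labels, and with exactly $A=36^t$ options per constraint, such that:*

- *If the formula is satisfiable, there are labelings $\sigma_1,\dots,\sigma_A$, each satisfying all constraints. Every option of every constraint is selected by exactly one of them. For every literal $(w,a)$, exactly $A/q$ of them give label $a$ to $w$.*
- *If the formula is unsatisfiable, every labeling satisfies at most a fraction $s=2^{-ct}$ of the constraints.*

Fix such an instance. Sections 4.1–4.3 prove the following gap.

**Lemma 9.** *Let $N=2q|E|$ and $n=AqN^q$. In time polynomial in $n$ and the size of the Label Cover instance, one can construct $n$ boxes in $\mathbb R^3$ such that:*

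- *If the formula is satisfiable, the boxes can be colored with $2A$ colors.*
- *If the formula is unsatisfiable, every independent set has at most $s^{1/5}n/A$ boxes.*

### 4.1 Definition of the boxes

**The planar pattern.** Let $M=q|U|$. Number the literals of $U$ by $1,\dots,M$, and do the same for $V$. Inside the open square $F=(-M,M)^2$, assign to the $j$-th literal of $V$ the unit square
$$Q_j=(j-1,\,j)\times(M-j,\,M+1-j),$$
and to the $i$-th literal of $U$ the reflected square $-Q_i$. An option that uses these two literals is represented by the rectangle
$$(-i,\,j)\times\big(-(M+1-i),\,M+1-j\big)\subseteq F.$$

This rectangle contains the origin, $Q_j$, and $-Q_i$. For $j'>j$ the square $Q_{j'}$ lies to its right, and for $j'<j$ it lies above it. The situation for the squares $-Q_{i'}$ is symmetric. This proves the following.

**Proposition 10.** *The rectangles of any two options intersect. The rectangle of an option contains the squares of the two literals that it uses, and is disjoint from the squares of all other literals.*

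**Windows.** Let $P=E\times\{1,2\}\times[q]$, so $|P|=N$. For $p=(e,i,a)\in P$, the *constraint of $p$* is $e$. The *literal of $p$* is $(w,a)$, where $w$ is the $i$-th variable of $e$.

Give each $p\in P$ an open square $W_p$ of side $1/N$ inside the square of its literal. We call it a *window*. By placing windows along the diagonals of the literal squares, we make them pairwise disjoint. Let $\varphi_p$ be the scaling and translation that maps $F$ onto $W_p$.

For a sequence $\pi=(p_1,\dots,p_h)$ put $\varphi_\pi=\varphi_{p_1}\circ\dots\circ\varphi_{p_h}$, with the identity for the empty sequence. If $\pi$ is a prefix of $\pi'$, then $\varphi_{\pi'}(F)\subseteq\varphi_\pi(F)$. If neither is a prefix of the other, these two squares are disjoint.

**The third coordinate.** Identify $P$ with $\{0,\dots,N-1\}$. For $\ell\in[q]$ and a sequence $\zeta=(z_\ell,\dots,z_q)$ over $P$, let $Z_\zeta$ be the open interval of length $N^{\ell-1}$ with lower endpoint $\sum_{j=\ell}^q z_jN^{j-1}$. If $\zeta'$ is a suffix of $\zeta$, then $Z_\zeta\subseteq Z_{\zeta'}$. If neither is a suffix of the other, the two intervals are disjoint.

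**Slots and boxes.** A *slot of level* $\ell\in[q]$ is a pair $(\pi,\zeta)$ of sequences over $P$ of the form
$$\pi=(p_1,\dots,p_{\ell-1}),\qquad\zeta=(z_\ell,\dots,z_q).$$
For each option of the constraint of $z_\ell$, the slot contains the box
$$\varphi_\pi(R)\times Z_\zeta,$$
where $R$ is the rectangle of that option. As the level increases, the boxes shrink in the first two directions and grow in the third.

Each level has $N^q$ slots and each slot has $A$ boxes, so there are $n=AqN^q$ boxes. Their coordinates are rationals with $O(q\log(MN))$ bits, and they can be computed within the claimed time.

**Lemma 11.** *Let $B$ and $B'$ be boxes in slots $(\pi,\zeta)$ and $(\pi',\zeta')$ of levels $\ell\le\ell'$.*

1. *If $\ell=\ell'$, they intersect if and only if their slots are equal.*
2. *If $\ell<\ell'$, they intersect if and only if $\pi$ is a prefix of $\pi'$, $\zeta'$ is a suffix of $\zeta$, and the option of $B$ uses the literal of $p'_\ell$, the $\ell$-th entry of $\pi'$.*

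*Proof.* By the two nesting properties, the boxes are disjoint unless $\pi$ is a prefix of $\pi'$ and $\zeta'$ is a suffix of $\zeta$. Assume that both conditions hold. Then the intervals in the third direction intersect.

If $\ell=\ell'$, the slots are equal, and the rectangles intersect by Proposition 10.

If $\ell<\ell'$, the projection of $B'$ to the plane lies in $\varphi_\pi(W_{p'_\ell})$. By Proposition 10, the projection of $B$ contains this square if the option of $B$ uses the literal of $p'_\ell$, and is disjoint from it otherwise. ∎

### 4.2 Satisfiable formulas

Let $\sigma_1,\dots,\sigma_A$ be the labelings from Lemma 8. For $p\in P$ with literal $(w,a)$, put
$$I_p=\{i\in[A]:\sigma_i(w)=a\}.$$
Then $|I_p|=A/q$.

For every sequence $\pi=(p_1,\dots,p_{\ell-1})$ with $\ell\le q$ we define an injection $c_\pi:[A]\to[2A]$, by induction on $\ell$. The set of colors *forbidden* for $\pi$ is
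$$\bigcup_{j<\ell}c_{(p_1,\dots,p_{j-1})}(I_{p_j}).$$
It has at most $(\ell-1)A/q<A$ elements, so we can choose $c_\pi$ to avoid it. A box in a slot $(\pi,\zeta)$ receives the color $c_\pi(i)$, where $\sigma_i$ is the unique labeling that selects its option.

Consider two distinct intersecting boxes $B,B'$, with the notation of Lemma 11. If $\ell=\ell'$, they represent different options in the same slot. These are selected by different labelings, so the colors differ because $c_\pi$ is injective.

If $\ell<\ell'$, let $\sigma_i$ select the option of $B$. This option uses the literal of $p'_\ell$, so $i\in I_{p'_\ell}$. Since $\pi=(p'_1,\dots,p'_{\ell-1})$, the color $c_\pi(i)$ of $B$ is forbidden for $\pi'$. Again the colors differ. This proves the first part of Lemma 9.

### 4.3 Unsatisfiable formulas

Now assume that no labeling satisfies more than a fraction $s$ of the constraints. We first show that choosing options for many constraints covers many windows.

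**Lemma 12.** *Let $\mathcal O$ be a collection of options that includes an option for at least a fraction $f$ of the constraints. Let $\beta$ be the fraction of elements of $P$ whose literal is used by an option in $\mathcal O$. Then*
$$\beta\ge\frac{f^{3/2}}{q\sqrt s}.$$

*Proof.* We may assume $f>0$. Call a constraint *covered* if $\mathcal O$ includes one of its options, and let $g\ge f$ be the fraction of covered constraints. For a variable $w$, let $\Lambda(w)$ be the set of labels $a$ such that $(w,a)$ is used by an option in $\mathcal O$.

For $e=(u,v)$ put $x_e=|\Lambda(u)|+|\Lambda(v)|$. The definition of $P$ gives $\sum_e x_e=\beta N=2q\beta|E|$. The average of $x_e$ over the covered constraints is therefore at most $2q\beta/g$.

Label each variable $w$ independently and uniformly from $\Lambda(w)$, and arbitrarily if this set is empty. A covered constraint $e=(u,v)$ is satisfied with probability at least
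$$\frac1{|\Lambda(u)|\,|\Lambda(v)|}\ge\frac4{x_e^2}.$$
By convexity of $x\mapsto4/x^2$, the expected fraction of satisfied constraints is at least
$$g\cdot\frac{4}{(2q\beta/g)^2}=\frac{g^3}{(q\beta)^2}.$$
This quantity is at most $s$, which gives the claim. ∎

Let $S$ be an independent set. By Lemma 11 it has at most one box in each slot. Call a slot *occupied* if it contains a box of $S$.

Choose $p_1,\dots,p_q,z_1,\dots,z_q\in P$ independently and uniformly. For $\ell\in[q]$, consider the $N$ slots
$$T_\ell(z)=\big((p_1,\dots,p_{\ell-1}),\,(z,z_{\ell+1},\dots,z_q)\big),\qquad z\in P.$$
Let $f_\ell$ be the fraction of them that are occupied. Call $p\in P$ *blocked at level $\ell$* if its literal is used by the option of a box of $S$ in one of these slots. Let $\beta_\ell$ be the fraction of $P$ that is blocked at level $\ell$.

Every constraint belongs to exactly $2q$ elements of $P$. The boxes of $S$ in these slots therefore provide options for at least a fraction $f_\ell$ of the constraints, and Lemma 12 gives
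$$\beta_\ell\ge\frac{f_\ell^{3/2}}{q\sqrt s}.\tag{1}$$
Moreover, $T_\ell(z_\ell)$ is a uniformly random slot of level $\ell$. Hence
$$|S|=N^q\sum_{\ell=1}^q\mathbb E[f_\ell].\tag{2}$$

The next lemma limits the total amount of blocking over all levels.

**Lemma 13.** $\displaystyle\sum_{\ell=1}^q\mathbb E[f_\ell\beta_\ell]\le1$.

*Proof.* Let $Y_\ell$ be the event that $T_\ell(z_\ell)$ is occupied and $p_\ell$ is blocked at level $\ell$.

Condition on $p_1,\dots,p_{\ell-1}$ and $z_{\ell+1},\dots,z_q$. This determines all slots $T_\ell(z)$ and the set of elements blocked at level $\ell$. The first condition in $Y_\ell$ then depends only on $z_\ell$, and the second only on $p_\ell$. These two variables are still independent and uniform. Thus $\Pr[Y_\ell]=\mathbb E[f_\ell\beta_\ell]$.

It remains to show that the events $Y_\ell$ are pairwise disjoint. Suppose that $Y_\ell$ and $Y_{\ell'}$ both occur, with $\ell<\ell'$. Since $p_\ell$ is blocked, some slot $T_\ell(z)$ contains a box $B\in S$ whose option uses the literal of $p_\ell$. Since $T_{\ell'}(z_{\ell'})$ is occupied, it contains a box $B'\in S$.

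The sequence $(p_1,\dots,p_{\ell-1})$ is a prefix of $(p_1,\dots,p_{\ell'-1})$, whose $\ell$-th entry is $p_\ell$. Whatever the value of $z$, the sequence $(z_{\ell'},\dots,z_q)$ is a suffix of $(z,z_{\ell+1},\dots,z_q)$. By Lemma 11, $B$ and $B'$ intersect. This contradicts the independence of $S$. ∎

Combining Jensen's inequality, (1), and Lemma 13, we obtain
$$\Big(\frac1q\sum_{\ell=1}^q\mathbb E[f_\ell]\Big)^{5/2}\le\frac1q\sum_{\ell=1}^q\mathbb E\big[f_\ell^{5/2}\big]\le\sqrt s\,\sum_{\ell=1}^q\mathbb E[f_\ell\beta_\ell]\le\sqrt s.$$
By (2), $|S|\le s^{1/5}qN^q=s^{1/5}n/A$. This establishes the second part of Lemma 9.

### 4.4 Choice of the parameters

*Proof of Theorem 3.* Apply Lemmas 8 and 9 to a formula of size $m$. If it is satisfiable, then $2A$ colors suffice, and hence $\mathrm{OPT}\ge n/(2A)$. If it is unsatisfiable, then $\mathrm{OPT}\le s^{1/5}n/A$, and hence at least $As^{-1/5}$ colors are needed. For either problem, an approximation ratio smaller than
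$$\Gamma=\tfrac12\,2^{ct/5}$$
therefore decides satisfiability. Both $n$ and the running time of the reduction are at most $m^{O(t\cdot18^t)}$.

For part 1, take $t$ to be a sufficiently large constant. The reduction is polynomial, and $\Gamma$ exceeds any prescribed constant.

For part 2, take $t=\lfloor\log_{18}\log m\rfloor$. The reduction takes time $2^{O(\log^3m)}$, and $\log n=O(\log^3m)$. Since $\Gamma=(\log m)^{\Omega(1)}$, we have $\Gamma>(\log n)^\gamma$ for an absolute constant $\gamma>0$ and all large $m$.

For part 3, take $t=\lceil5(\log_2\rho+2)/c\rceil$, so that $\Gamma>\rho$. Then $t\cdot18^t\le\rho^{O(1)}$, and so $n\le m^{\rho^{\kappa-1}}$ for an absolute constant $\kappa$. With $\delta=\rho^{-\kappa}$ we get $n^\delta\le m^{1/\rho}\le\sqrt m$. The assumed algorithm would decide 3SAT in time $2^{O(\sqrt m)}$. By the sparsification lemma [27], ETH excludes time $2^{o(m)}$. ∎

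Theorem 4 needs a separate and simpler reduction, which is given in Appendix B.

## 5 Open Problems

The main remaining question is the exponent of the logarithm. Our $\gamma$ is a small constant inherited from parallel repetition, while the upper bound for $d=3$ has exponent $1$. Our lower bound also does not improve with the dimension. We do not know whether the exponent must grow with $d$.

In FPT time, Theorems 1 and 4 place the best ratio for $d=3$ between a constant larger than $1$ and $16$. Its exact value is open, as is the question whether the exponential dependence on $d$ in Theorem 1 is necessary.

## A Omitted Proof for Section 4

*Proof of Lemma 8.* We use two published results.

- **Gap 3-coloring [24].** There are a constant $\eta>0$ and a polynomial-time reduction from 3SAT to graphs $H$ with the following property. If the formula is satisfiable, $H$ is 3-colorable. Otherwise, every assignment of three colors leaves at least a fraction $\eta$ of the edges monochromatic.
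- **Parallel repetition [25].** If a two-prover one-round game has value at most $1-\eta'$, where $\eta'>0$, then its $t$-fold repetition has value at most $2^{-ct}$. The constant $c>0$ depends only on $\eta'$ and the sizes of the answer sets.

Consider the following game. Choose a uniformly random edge of $H$ and a uniformly random endpoint of it. One prover receives the edge and answers with one of the six proper colorings of its endpoints. The other receives the chosen endpoint and answers with a color. They win if they agree on that endpoint.

The second prover's strategy is a coloring of $H$. On each of its monochromatic edges the provers lose with probability at least $1/2$. For an unsatisfiable formula the value is thus at most $1-\eta/2$, and the $t$-fold repetition has value at most $2^{-ct}$ for an absolute constant $c>0$.

To obtain label sets of equal size, we use $2t$ copies and exchange the roles of the provers in the last $t$. Let $U$ and $V$ be disjoint copies of
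$$E(H)^t\times V(H)^t\qquad\text{and}\qquad V(H)^t\times E(H)^t.$$
A pair $(u,v)$ is a constraint if, in each of the $2t$ positions, the vertex is an endpoint of the edge. A label specifies an answer in every position, so each variable has $6^t3^t=q$ labels. A pair of labels is an option if it wins in all positions. Options correspond to choices of a proper coloring for each of the $2t$ edges, so there are $6^{2t}=A$ of them.

Suppose that the formula is unsatisfiable. After fixing the last $t$ positions of a random constraint, any labeling becomes a strategy for the $t$-fold game in the first $t$ positions. Hence it satisfies at most a fraction $2^{-ct}$ of the constraints.

Suppose that $\psi$ is a proper 3-coloring of $H$. For each sequence $(\theta_1,\dots,\theta_{2t})$ of permutations of the three colors, answer according to $\theta_i\circ\psi$ in position $i$. This gives $A$ labelings, each satisfying all constraints. Prescribing the coloring of an edge in position $i$ determines $\theta_i$, so each option is selected exactly once. Prescribing the color of a vertex leaves two choices for $\theta_i$. Each variable has $t$ edge positions and $t$ vertex positions, so it receives each label in exactly $2^t=A/q$ of the labelings. ∎

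## B Proof of Theorem 4

We use the Parameterized Inapproximability Hypothesis of [21], which follows from ETH [18]. With the standard degree reduction by expanders (see [12, 21]), it reads as follows. There are constants $\eta>0$ and $\Delta$ such that no algorithm with running time $f(k)D^{O(1)}$ distinguishes satisfiable binary constraint systems from those in which every assignment violates at least a fraction $\eta$ of the constraints. Here the variables are $1,\dots,k$, the domain is $[D]$, and the constraint graph is simple with all degrees between $1$ and $\Delta$.

We encode values by small translations, as in Marx's reduction for squares [22]. The third dimension lets wires cross. Let $m\ge k/2$ be the number of constraints.

*Construction.* For each variable $v$, let $K_v$ be the boundary of the square $[10v,10(k+v)]^2$, oriented counterclockwise. Any two of these curves cross twice, and no point lies on three of them. The *nodes* are the $4k$ corners and, for each constraint $\{u,v\}$, one crossing of $K_u$ and $K_v$.

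A node $(x,y)$ has the *base box* $(x-1,x+1)\times(y-1,y+1)\times(0,2)$. Between two consecutive nodes of a curve we put another base box, called a *link*. Along the curve it exactly fills the gap between the two node boxes. Across the curve it is centered and has width $1$. Its third interval is $(0,1)$ if it is horizontal and $(1,2)$ if it is vertical. In total there are $k'=8k+3m\le19m$ base boxes.

Let $\mu=1/(10D)$. The MISB instance consists of the following translates.

- For a link of $K_v$ and each $a\in[D]$, translate by $a\mu$ in the direction of $K_v$.
- For a corner of $K_v$ and each $a\in[D]$, translate by $a\mu$ in the incoming direction and by $a\mu$ in the outgoing direction.
- For the node of a constraint $\{u,v\}$ and each pair $(a,b)$ that satisfies it, translate by $a\mu$ in the direction of $K_u$ and by $b\mu$ in the direction of $K_v$.

Each translate thus specifies a value for every curve to which its base box belongs.

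*Correctness.* No coordinate moves by more than $1/10$. Hence translates of the same base box pairwise intersect. Horizontal and vertical links are disjoint in the third direction, so translates of different base boxes can intersect only for a link and one of its two nodes. For such a pair, let $a$ and $a'$ be the values of the earlier and the later box along the curve. The two boxes intersect exactly when $a>a'$.

A satisfying assignment therefore gives $k'$ disjoint boxes.

Conversely, consider an independent set of size at least $(1-\varepsilon)k'$. Call $v$ *intact* if the set contains a translate of every base box of $K_v$. The values along an intact curve are cyclically nondecreasing, so they are all equal. Assign this value to $v$, and give the other variables arbitrary values. Every constraint between two intact variables is then satisfied.

Each base box belongs to at most two curves, so at most $2\varepsilon k'$ variables are not intact. At most $2\Delta\varepsilon k'\le38\Delta\varepsilon m$ constraints are therefore violated. For a constant $\varepsilon<\eta/(38\Delta)$, a PAS run with parameter $k'=O(k)$ would distinguish the two cases in time $f(k)D^{O(1)}$. This contradicts ETH. ∎
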